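\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amssymb,amsmath,amsthm,mathtools}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbb V}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\one}{\mathbf 1}
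\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Local mean values of the Delta function]{The Erd\H os--Hooley Delta function on integers with a given number of prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of magnitude of $\sum_{n\le x,\ \omega(n)=r}\Delta(n)$, uniformly for $1\le r\ll\log\log x$. For $\log\log x\le r\le(2-\eps)\log\log x$ it is $x(\log\log x)^\zeta$, where $\zeta$ is defined by an entropy problem on binary trees. This replaces a lower bound of Ford, Koukoulopoulos and Tao by the true order, and confirms their prediction that the sum has essentially the same size throughout this range. There are transitions at $r/\log\log x=1/\log3$, $1$ and $2$, and the estimates hold uniformly across all three. We also find the order of the number of $n\le x$ with $\Delta(n)>t$, for $(\log\log x)^\zeta\le t\le(\log x)^{\log4-1}$.
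\end{abstract}

\maketitle

\section{Introduction}

The concentration of the divisors of a natural number $n$ is measured by the \emph{Erd\H os--Hooley Delta function}
\[
\Delta(n)\coloneqq\max_{u\in\R}\#\{d|n:e^u<d\le e^{u+1}\},
\]
whose mean value was first studied by Hooley \cite{hooley}. Write $\Log x\coloneqq\max\{1,\log x\}$ and $L\coloneqq\Log\Log x$. The best bounds in the literature are
\begin{equation}\label{known}
xL^{1+\eta_*-\eps}\ll_\eps\sum_{n\le x}\Delta(n)\ll xL^{5/2}.
\end{equation}
The upper bound is due to La Bret\`eche and Tenenbaum \cite{BT}, who refined the method of Koukoulopoulos and Tao \cite{KT}; see \cite{BT2} for weighted moments. The lower bound, which improved on \cite{HT}, is the main theorem of Ford, Koukoulopoulos and Tao \cite{FKT}. Its exponent $\eta_*>0.3533$ comes from the work of Ford, Green and Koukoulopoulos \cite{FGK} on equal subset sums.

The lower bound is deduced in \cite{FKT} from a local one. In a random model of the integers, each value $r\in[(1+\eps)L,(2-\eps)L]$ of the number $\omega(n)$ of prime factors contributes $\gg_\eps L^{\eta_*-\eps}$ to the mean. It is suggested there that the sums
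\[
S_r(x)\coloneqq\sum_{n\le x,\ \omega(n)=r}\Delta(n)
\]
have roughly the same size for all these $r$. We shall find the order of $S_r(x)$ for every $r\ll L$. The exponents that occur are defined as follows, with $\HH$ denoting Shannon entropy.

\begin{definition}\label{def}
A \emph{tree} is a finite non-empty set $\CT$ of binary words, called \emph{nodes}, that is closed under taking prefixes. A word $v$ has children $v0,v1$ and, unless it is the root, a parent $v^-$. The \emph{leaves} are the children of nodes that are not themselves nodes. A \emph{subtree} is a subset of $\CT$ that is a tree. For a function $z$ from the leaves to $\{0,1\}$, let $X_v$ be its value at the leftmost leaf under $v1$ minus its value at the leftmost leaf under $v0$. Given positive weights on the nodes with $y_v\ge y_{v^-}$, put
\[
\Phi(\CT)\coloneqq\max\int_0^\infty\HH\big((X_v)_{y_v>\lambda}\big)\,d\lambda,
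\]
the maximum being over all probability distributions for $z$.

For $1/\log3<\kappa\le1$, let $\ell\coloneqq\log\big(2/(e^{1/\kappa}-1)\big)$. A weighted tree is \emph{admissible} if its root has weight $1$, its other nodes satisfy $y_v\ge\ell^{-1}\log(3/2)\,y_{v^-}$, and
\[
\kappa\Phi(\CA)-\sum_{v\in\CA}y_v\ge\kappa\log3-1\quad\text{for every subtree }\CA.
\]
For $K\ge1$, let $m(K)$ be the largest number of leaves of an admissible tree of total weight at most $K$. We set
\[
\zeta(\kappa)\coloneqq\lim_{K\to\infty}\frac{\log m(K)}{\log K},\qquad\zeta\coloneqq\zeta(1),
\]
and $\zeta(\kappa)\coloneqq0$ for $\kappa\le1/\log3$.
\end{definition}

We shall see that the limit exists, and that
\begin{equation}\label{zeta-bounds}
\frac{\log2}{\log(\ell^{-1}\log4)}\le\zeta(\kappa)\le\frac{\log2}{\log(\ell^{-1}\log(9/4))}<0.42\qquad(1/\log3<\kappa\le1).
\end{equation}
Let $\pi_r(x)$ be the number of $n\le x$ with $\omega(n)=r$.

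\begin{theorem}\label{main}
Fix $A\ge3$. For large $x$, uniformly for integers $1\le r\le AL$, we have
\[
S_r(x)\asymp
\begin{dcases}
\pi_r(x)\,L^{\zeta(r/L)}\Log\Big(\frac{L}{1+|L-r\log3|}\Big)\frac{L}{L-r+\sqrt L}&\text{if }r\le L,\\
x\big(2L-r+\sqrt L\big)^{\zeta}&\text{if }L\le r\le2L,\\
\frac{2^r\pi_r(x)}{\log x}\Big(\frac{L}{r-2L+\sqrt L}\Big)^{1+\zeta}&\text{if }r\ge2L.
\end{dcases}
\]
\end{theorem}

Summation over $r$ gives
\begin{equation}\label{global}
\sum_{n\le x}\Delta(n)\asymp xL^{1+\zeta},
\end{equation}
so that $\zeta\ge\eta_*$ by \eqref{known}. Each $r\in[L,(2-\eps)L]$ thus carries a proportion $\asymp_\eps1/L$ of the total. We can also say which values of $\Delta$ are responsible for \eqref{global}.

\begin{theorem}\label{tail}
For large $x$, uniformly for $L^\zeta\le t\le(\log x)^{\log4-1}$, we have
\[
\#\{n\le x:\Delta(n)>t\}\asymp\frac xt\Big(L-\frac{\log t}{\log4-1}+\sqrt L\Big)^\zeta.
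\]
\end{theorem}

In this range, Theorem \ref{tail} is the sharp form of the weak $L^1$ estimate on which \cite{KT} is based.

Here is an outline of the proofs. Let $n_{<y}$ be the part of $n$ composed of primes below $y$. Following the heuristic of \cite{KT} and the lower bound argument of \cite{FKT}, we split $n$ at the point $y$ where $\tau(n_{<y})/\log y$ is largest. We show that the logarithms of the divisors of $n_{<y}$ are spread evenly, so that $\Delta(n_{<y})$ is comparable to this ratio. The remaining primes, which occupy a range of length $s$ on the $\log\log$ scale, contribute a factor $s^\zeta$.

Most of the work goes into finding this last factor up to a constant. A family of close divisors has a tree structure, obtained by splitting it repeatedly at the largest prime on which its members disagree. The relations attached to the nodes can be linearly dependent. We prove an entropy inequality showing that such dependence never helps, and conversely we realize any admissible tree by solving its relations one at a time.

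\begin{rems*}
(a) For $r\le L/\log3$ and for $r\ge(2+\eps)L$, the answer does not involve Definition \ref{def}. For example, the mean $S_r(x)/\pi_r(x)$ is bounded for $r\le(1/\log3-\eps)L$, and has order $\log\log\log x$ for $r=L/\log3+O(1)$.

(b) A lower bound with exponent $3/2$ in \eqref{known} is quoted in \cite{FKT} from an early version of \cite{BT}. The theorem in the current version of \cite{BT} contains only the upper bound. The exponent $3/2$ is ruled out by \eqref{zeta-bounds} and \eqref{global}.

(c) Flags, entropy conditions and nested recursions for optimal measures were brought into this subject in \cite{FGK}. That theory has since been developed in \cite{HZ,MS} for a fixed number of subsets, whereas here the number grows like a power of $L$. We obtain neither a closed form for $\zeta$ nor asymptotic formulae.
\end{rems*}

\section{Notation and basic estimates}

Implied constants, and the positive constants $c,C$, may depend on $A$ and on any parameter shown as a subscript. They never depend on $\kappa$ or $r$. We write $\E[X;\mathcal E]$ for the expectation of $X\one_{\mathcal E}$, $\lg$ for the binary logarithm, and $Q(\mu)\coloneqq\sup_u\mu((u,u+1])$. Throughout,
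\[
\delta\coloneqq\kappa\log3-1.
\]

For a finite real sequence $\mathbf a$, let $\Delta(\mathbf a)$ be the largest number of sets of indices whose sums lie in an interval $(u,u+1]$. Adding a term multiplies $\Delta(\mathbf a)$ by a factor in $[1,2]$. Moving the terms by a total distance $E$ multiplies it by at most $2+E$. If $\mathbf a$ has $N$ positive terms with sum $\Sigma$, and $R\ge1$, then covering by unit intervals gives
\begin{equation}\label{split}
\frac{2^N}{\Sigma+2R}\Delta(\mathbf b)\le\Delta(\mathbf a,R\mathbf b)\le(2+\Sigma/R)\Delta(\mathbf a)\Delta(\mathbf b).
\end{equation}
The left inequality is the pigeonhole lemma of \cite{FKT}.

Under $\P_\kappa$, let $t_1,t_2,\dots$ be a Poisson process of intensity $\kappa$ on $(0,\infty)$, and put $a_i\coloneqq e^{t_i}$. We call $(j-1,j]$ the $j$th \emph{cell}, and label the points cell by cell, in random order within each cell. Given the number of points in each cell, the $a_i$ are independent, and those in the $j$th cell have density at most $e^{1-j}$. For the $a_i$ with $t_i\le T$, let $N(T)$ be their number, $\Sigma_T$ their sum, $\Delta_T$ their value of $\Delta$, and $\mu_T$ the law of the sum of a uniformly random subset. Put
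\[
W(j)\coloneqq N(j)\log2-j,\qquad\text{so that}\qquad\Delta_j=e^{j+W(j)}Q(\mu_j).
\]

\begin{proposition}\label{transfer}
Let $\phi$ be positive and non-decreasing on $[1,\infty)$, with $\phi(kz)\le k^2\phi(z)$ for $k\ge1$. Uniformly in $\phi$ and in $1\le r\le AL$, we have
\[
\sum_{n\le x,\ \omega(n)=r}\phi(\Delta(n))\asymp\pi_r(x)\,\E\big[\phi(\Delta_{\lfloor L\rfloor})\,\big|\,N(\lfloor L\rfloor)=r\big].
\]
\end{proposition}

\begin{proof}
Put $k=r-1$. The Sathe--Selberg theorem \cite[Chapter II.6]{ten} gives
\begin{equation}\label{sathe}
\pi_r(x)\asymp\frac{x}{\log x}\frac{L^k}{k!}\asymp\frac{xr}L\,\P_1(N(\lfloor L\rfloor)=r).
\end{equation}
The quantity $D(k,T)\coloneqq\E[\phi(\Delta_T)\,|\,N(T)=k]$ does not depend on the intensity, and $D(k,T)\le D(k+1,T)\le4D(k,T)$. Conditioning on the number of points in $(T,T']$, we find that $(T/T')^k\le D(k,T')/D(k,T)\le(4-3T/T')^k$. The expectation in the statement is therefore $\asymp D(k,T)$ for any $T=L+O(1)$.

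Let $w_p=1/p+O(1/p^2)$ be positive. By the prime number theorem, $\sum_{p\le z}w_p=\log\log z+b+O(1/\log^2z)$ for a constant $b$. Divide $(-b,\infty)$ into consecutive intervals of lengths $w_2,w_3,w_5,\dots$, and let $p(t)$ be the prime whose interval contains $t$. Then $\log p(t)=e^t+O(e^{-t})$. For a large constant $B$, take $u_1,\dots,u_k$ independent and uniform on $(B,B+T]$, and put $Z=\phi(\Delta(\log p(u_1),\dots,\log p(u_k)))$. Deleting two terms shows that
\begin{equation}\label{delete}
\E[Zf(u_i,u_j)]\le16\,\E Z\cdot\E f(u_i,u_j)\qquad(f\ge0),
\end{equation}
and the same holds with $e^{u_i}$ in place of $\log p(u_i)$. We apply both versions to the terms of $(2+C\sum_ie^{-u_i})^2$, whose mean is bounded, and obtain $\E Z\asymp_BD(k,T)$.

For the upper bound, let $\mathcal S$ be the sum of $\phi(\Delta(n))/n$ over $n\le x$ with $\omega(n)=k$. From $\log n=\sum_{p^\nu\|n}\log p^\nu$, $\Delta(np^\nu)\le(\nu+1)\Delta(n)$ and Chebyshev's estimate,
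\[
\sum_{n\le u,\ \omega(n)=r}\phi(\Delta(n))\log n\ll u\mathcal S\qquad(u\le x).
\]
So our sum is $\ll x\mathcal S/\log x$. Now $\Delta(\prod p_i^{\nu_i})\le\Delta(\prod p_i)\prod\nu_i$. Take $w_p=\sum_{\nu\ge1}\nu^2p^{-\nu}$ and $T=L$, and delete each prime $p(t)$ with $t\le B$ at the cost of a factor $4$. This gives $\mathcal S\le(L+O(1))^k\,\E Z/k!$, as required.

For the lower bound take $w_p=1/p$ and $T=L-2B$. If $B$ is large, then \eqref{delete} and Markov's inequality show that tuples with a repeated prime, or with product above $x^{1/3}$, contribute at most half of $\E Z$. A squarefree product $n$ occurs with probability at most $k!/(nT^k)$. It remains to multiply each such $n\le x^{1/3}$ by the $\gg x/(n\log x)$ primes in $(\sqrt x,x/n]$.
\end{proof}

\begin{lemma}\label{moment}
Let $a_1,\dots,a_n$ be independent real random variables with densities at most $\rho_1,\dots,\rho_n$. Let $w$ be a measure on $\{0,\pm1\}^n$ of mass at most $1$, and let $\fm_i$ be the largest mass of a set of vectors that agree in all coordinates after the $i$th. If $F\ge0$ and $f(u)=\sum_\xi w(\xi)F(u-\xi\cdot\mathbf a)$, then for integers $q\ge1$ we have
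\[
\E\int_\R f^q\le3^{q^2}\|F\|_1\Big(\fm_0\|F\|_\infty+\|F\|_1\sum_{i=1}^n\fm_i\rho_i\Big)^{q-1}.
\]
\end{lemma}

\begin{proof}
Expand $f^q$ as a sum over $\xi^0,\dots,\xi^{q-1}$. For $l\ge1$, let $i_l$ be the least $i\ge0$ such that, in the coordinates after the $i$th, $\xi^l$ lies in the affine span of its predecessors. That span contains at most $3^q$ vectors with entries in $\{0,\pm1\}$. So, given $i_l$ and the predecessors, the possible $\xi^l$ have mass at most $3^q\fm_{i_l}$.

By Gaussian elimination the non-zero $i_l$ are distinct, and the corresponding vectors $\xi^l-\xi^0$ have a non-singular minor in these coordinates. Bound the factors with $i_l=0$ by $\|F\|_\infty$, and integrate the others over $u$ and the $a_{i_l}$. The Jacobian is a non-zero integer, so this integral is at most $\|F\|_1\prod_{i_l>0}(\rho_{i_l}\|F\|_1)$. Now sum over the $i_l$.
\end{proof}

For $F=\one_{[-1,1]}$ we have $\int f^q\ge Q(\mu)^q$, where $\mu$ is the image of $w$ under $\xi\mapsto\xi\cdot\mathbf a$. In particular, conditionally on the cell counts,
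\begin{equation}\label{Q}
\E\,Q(\mu_T)^q\ll_q\Big(e^{-T}\sum_{j=0}^Te^{W(j)-W(T)}\Big)^{q-1}.
\end{equation}

\section{Main reduction}

For integers $j,s\ge0$, let $\DD_j$ be the event that $W(i)\le W(j)$ for $i=0,\dots,j$, and $\CB_s$ the event that $W(i)\le0$ for $i=0,\dots,s$. Put
\[
R_j\coloneqq(2+e^{-j}\Sigma_j)e^{-W(j)}\Delta_j,\qquad M_\kappa(s)\coloneqq(s+1)^{\zeta(\kappa)}\Log\min\{s+1,1/|\delta|\}.
\]
Call a non-negative random variable \emph{tame} if it is $\ll1+\sum_{u\ge1}X_u$, where $X_u\ge0$ depends on at most $u$ cells and $\|X_u\|_p\ll_pu^{-10}$ for all $p<\infty$. The theorems rest on three propositions, each uniform in the intensity and in $j$ or $s$.

\begin{proposition}\label{dense}
For $3/2\le\theta\le2A$, the variable $R_j\one_{\DD_j}$ is tame under $\P_\theta$.
\end{proposition}

\begin{proposition}\label{upper}
For $3/4\le\kappa\le1$, the variable $\Delta_s\one_{\CB_s}/M_\kappa(s)$ is tame under $\P_\kappa$.
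\end{proposition}

\begin{proposition}\label{lower}
For each $\eps>0$ there is $c_\eps>0$ such that $\P_\kappa(\Delta_s\ge c_\eps M_\kappa(s))\ge1-\eps$ for $3/4\le\kappa\le1$.
\end{proposition}

The first is proved in Section \ref{sec:dense}, and the other two in Sections \ref{sec:entropy}--\ref{sec:end}. We begin by converting them into local estimates.

Let $G_s(z)\coloneqq(s+1)^{-1/2}e^{-|z|/\sqrt{s+1}}$, so that $\P_\theta(N(s)=b)\ll G_s(2(b-\theta s))$ for $\theta\asymp1$. If $Y\ge0$ depends on $u\ge1$ cells, then
\[
\E_\theta[Y;N(s)=b]\ll u\|Y\|_2\,G_s(b-\theta s).
\]
For $u>s/2$ this is the Cauchy--Schwarz inequality. For $u\le s/2$ we first condition on the $u$ cells, and use that their centred count $Z$ satisfies $\E e^{2|Z|/\sqrt{s+1}}\ll1$. Hence every tame $X$ satisfies
\begin{equation}\label{local-up}
\E_\theta[1+X^2;N(s)=b]\ll G_s(b-\theta s).
\end{equation}

Next put $\DD_j^*=\DD_j\cap\{\Sigma_j\le Ce^j\}$ and $\CB_s^*=\CB_s\cap\{\Delta_s\ge cM_\kappa(s)\}$. In the ranges of the propositions, the drift of $W$ is at least $0.03$ under $\P_\theta$ and at most $-0.3$ under $\P_\kappa$. With Proposition \ref{lower}, this gives $\P_\theta(\DD_j^*)\gg1$ and $\P_\kappa(\CB_s^*)\gg1$ for suitable $c,C$. Moreover, for large $j$ and $s$,
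\begin{equation}\label{local-low}
\P_\theta(\DD_j^*,N(j)=a)\gg j^{-1/2},\qquad\P_\kappa(\CB_s^*,N(s)=b)\gg s^{-1/2}
\end{equation}
whenever $a=\theta j+O(\sqrt j)$ and $b=\kappa s+O(\sqrt s)$. For the second bound, impose $\CB^*$ and a count within $O(\sqrt s)$ of the mean on the first half of the cells, and apply Stirling's formula to the count in the second half. The probability that $W$ is ever positive in the second half is exponentially small. The first bound is proved in the same way, with the order of the cells reversed.

For the rest of this section we round $L$ down to an integer. Let $J$ be the point of $\{0,\dots,L\}$ where $W$ is largest; it is unique since $\log2$ is irrational. Put $s=L-j$. Then $J=j$ exactly when $\DD_j$ holds and the next $s$ cells, shifted to the origin, satisfy $\CB_s$. If $\Delta_s'$ refers to these shifted cells, \eqref{split} gives
\begin{equation}\label{factor}
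\frac{e^{W(j)}}{2+e^{-j}\Sigma_j}\Delta_s'\le\Delta_L\le e^{W(j)}R_j\Delta_s'.
\end{equation}
On the first $j$ cells we have $e^{W(j)}\,d\P_\kappa=e^{(\kappa-1)j}\,d\P_{2\kappa}$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $I_j=\E_\kappa[\Delta_L;N(L)=r,J=j]$. By Proposition \ref{transfer}, for any $\kappa$,
\[
S_r(x)\asymp\frac{\pi_r(x)}{\P_\kappa(N(L)=r)}\sum_{j=0}^LI_j.
\]
For $3/4\le\kappa\le A$, Proposition \ref{dense}, \eqref{local-up} and \eqref{factor} give
\begin{equation}\label{I}
I_j\ll e^{(\kappa-1)j}\sum_{a+b=r}G_j(a-2\kappa j)\,\E_\kappa[\Delta_s;\CB_s,N(s)=b].
\end{equation}
If also $\kappa\le1$, Proposition \ref{upper} turns this into
\begin{equation}\label{I-up}
I_j\ll e^{(\kappa-1)j}M_\kappa(s)\,G_L\big((r-\kappa L-\kappa j)/2\big).
\end{equation}
In the other direction, still for $\kappa\le1$,
\begin{equation}\label{I-low}
I_j\gg e^{(\kappa-1)j}M_\kappa(s)L^{-1/2}\qquad\text{if }r=\kappa(L+j)+O(\sqrt L).
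\end{equation}
To see this, impose the starred event and a count within $O(\sqrt L)$ of the mean on the shorter of the two ranges, and use \eqref{local-low} on the longer one.

For $3L/4\le r\le L$, take $\kappa=r/\log\log x$, so that $\P_\kappa(N(L)=r)\asymp L^{-1/2}$. With $H=L/(L-r+\sqrt L)$, the bound \eqref{I-up} and the cases $j\le H$ of \eqref{I-low} give $\sum I_j\asymp HM_\kappa(L)L^{-1/2}$, as required. The conditional mean in Proposition \ref{transfer} is non-decreasing in $r$, so it is $\asymp1$ for $r\le3L/4$. This completes the first case.

For $L\le r\le2L+\sqrt L$, take $\kappa=1$. Then $r-L-j=s-(2L-r)$ and $M_1(s)\asymp(s+1)^\zeta$. Hence $\sum I_j\asymp(|2L-r|+\sqrt L)^\zeta$. By \eqref{sathe}, this proves the second case, and the third when $r\le2L+\sqrt L$.

For larger $r$, take $\kappa=r/(2L)$ and $H=1/(\kappa-1)\le2\sqrt L$. On $s$ cells, the density $d\P_\kappa/d\P_1$ is $\kappa^{N(s)}e^{-s/H}$. Its $L^q(\P_1)$ norm is $\exp(s\int_1^\kappa(u^{q-1}-1)\,du)$, which is at most $e^{s/(2H)}$ for a fixed $q>1$ close enough to $1$. So H\"older's inequality, Proposition \ref{upper} and \eqref{I} give
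\[
I_j\ll e^{(\kappa-1)L}(j+1)^{-1/2}(s+1)^\zeta e^{-s/(2H)}.
\]
For $s\le H$ the density is at least $1/e$, so \eqref{I-low} holds with $M_1(s)$ in place of $M_\kappa(s)$. Thus $\sum I_j\asymp e^{(\kappa-1)L}L^{-1/2}H^{1+\zeta}$. Since $\P_\kappa(N(L)=r)\asymp2^{-r}e^{\kappa L}L^{-1/2}$, the third case follows.
\end{proof}

The theorem and the monotonicity just used show that $S_r(x)\ll xL^\zeta$ for all $r\le10L$. Larger $r$ contribute $\ll\sum_{n\le x}\tau(n)2^{\omega(n)-10L}\ll x$, and \eqref{global} follows.

\begin{proof}[Proof of Theorem \ref{tail}]
Put $\phi_t(z)=\min\{1,z^2/t^2\}$ and
\[
j_0=\frac{\log(t/L^\zeta)}{\log4-1},\qquad\Psi(t)=\frac{(|L-j_0|+\sqrt L)^\zeta}{t}.
\]
We claim that $\E_1\phi_t(\Delta_L)\asymp\Psi(t)$ for $0\le j_0\le L$. Write $w=a\log2-j$ and $w_j=\log(t/(s+1)^\zeta)$, and note that $w_j=(\log4-1)j_0+O(\sqrt{j+1})$. By \eqref{local-up} and \eqref{factor},
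\[
\E_1[\phi_t(\Delta_L);J=j,N(j)=a]\ll G_j(a-2j)\,e^{-w}\min\{1,e^{2w-2w_j}\}=G_j(a-2j)\,e^{-w_j-|w-w_j|}.
\]
The sum over $a$ is $\ll t^{-1}(s+1)^\zeta G_j(c(j-j_0))$, and the sum of this over $j$ is $\ll\Psi(t)$.

If $j_0$ is bounded, the lower bound follows from Proposition \ref{lower}. Otherwise take $j$ with $\sqrt{j_0}\le j_0-j\le2\sqrt{j_0}$, and $a$ with $|w-w_j|\le1$. By \eqref{local-low}, with probability $\gg e^{-w_j}j^{-1/2}\gg\Psi(t)j_0^{-1/2}$ we have $N(j)=a$ and both starred events hold. In that case $J=j$ and $\Delta_L\gg t$. Summing over $j$ proves the claim.

Values $r\notin[L/10,10L]$ have frequency $O(e^{-L/2})$, both among $n\le x$ and in the model, and this is $o(\Psi(t))$. So Proposition \ref{transfer} and \eqref{sathe} give $\sum_{n\le x}\phi_t(\Delta(n))\asymp x\Psi(t)$. Finally,
\[
\phi_{Bt}(z)-B^{-2}\phi_t(z)\le\one_{z>t}\le\phi_t(z),
\]
and $\Psi(Bt)\sim\Psi(t)/B$ as $x\to\infty$. We take $B$ to be a large constant.
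\end{proof}

\section{Proof of Proposition \ref{dense}}\label{sec:dense}

Let $k(z)=\max\{0,1-|z|\}$ and $k_u(z)=e^uk(e^{u-j}z)$. Then
\[
e^{-W(j)}\Delta_j\le2\|k_j*\mu_j\|_\infty\le2+2\sum_{u=1}^j\|(k_u-k_{u-1})*\mu_j\|_\infty.
\]
The $u$th term does not decrease if we keep only the points in the last $u$ cells. After shifting these cells to the origin, it becomes
\[
Y_u\coloneqq e^u\|\psi*\mu_u\|_\infty,\qquad\psi(z)\coloneqq k(z)-e^{-1}k(z/e),
\]
and $\DD_j$ implies $\DD_u$ for the shifted cells. Also $e^{-j}\Sigma_j\le\sum_{u\le j}e^{1-u}(N(j)-N(j-u))$. It is therefore enough to show that each $L^p$ norm of $Y_u\one_{\DD_u}$ decays exponentially. By \eqref{Q}, $\|Y_u\one_{\DD_u}\|_q\ll_que^{u/q}$ for every $q$. So by H\"older's inequality we need only prove that
\begin{equation}\label{Y}
\P_\theta(Y_u>e^{-u/1000})\ll e^{-cu}.
\end{equation}

We may discard events of exponentially small probability. Condition on cell counts with $|N(i)-\theta i|\le\eta u$ for $i\le u$, where $\eta$ is a small constant. Put $v=\lceil u/2\rceil$ and $F=|\psi*\mu_v|$. By \eqref{Q} with $q$ large, we may assume that $\|F\|_\infty\le e^{-v+u/1000}$.

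A point whose cell lies beyond $\eta u+\log\max\{1,1/|\tau|\}$ satisfies $\E\cos^2(\pi\tau a_i)=1/2+O(e^{-\eta u})$. As $\theta\log2>1.03$, we obtain
\[
\E|\widehat\mu_v(\tau)|^2\ll e^{O(\eta u)}\big(e^{-v}\max\{1,1/|\tau|\}\big)^{1.03}.
\]
Since $\widehat\psi(\tau)\ll\min\{|\tau|,1/|\tau|\}$, Plancherel's theorem gives $\E\|F\|_2^2\ll e^{O(\eta u)-1.03v}$. The support of $F$ has measure $O(ue^v)$, so we may assume that $\|F\|_1\le e^{-u/200}$.

Now fix $F$, and apply Lemma \ref{moment} to the points in $(v,u]$, with $w$ uniform on the vectors of zeros and ones. Here $\fm_0\le e^{O(\eta u)-1.03(u-v)}$ and $\sum\fm_i\rho_i\ll e^{O(\eta u)-u}$. The function $\psi*\mu_u$ is $2$-Lipschitz, so
\[
\E\|\psi*\mu_u\|_\infty^{q+1}\ll_q\E\int|\psi*\mu_u|^q\ll_qe^{-1.004(q-1)u}.
\]
Markov's inequality with $q$ large gives \eqref{Y}. \qed

\section{The entropy of a weighted tree}\label{sec:entropy}

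Let $V$ be a finite-dimensional real vector space. Giving positive weights to the vectors of a basis defines a \emph{filtration} $\CF$, in which $\CF_\lambda$ is spanned by the vectors of weight at most $\lambda$. Its \emph{degree} is the sum of the weights, which equals $\int_0^\infty\dim(V/\CF_\lambda)\,d\lambda$. Given a finite set $\Omega\subset V$ containing $0$ and a \emph{potential} $\phi:\Omega\to\R$, define the \emph{profile}
\[
h(\lambda)\coloneqq\max\Big(\E\phi(z)+\int_0^\infty\HH(z+\CF_\alpha)\,d\alpha\Big),
\]
where $z$ ranges over random elements of $\Omega\cap\CF_\lambda$. We call $h(\infty)$ the \emph{value}.

Let $0=\lambda_0<\lambda_1<\dots<\lambda_n$ be a grid containing the weights. Put $\phi_0=\phi$, and for a coset $S$ of $\CF_{\lambda_j}$ meeting $\Omega$ put
\begin{equation}\label{rec}
\phi_j(S)=\lambda_j\log\sum_{S'}e^{\phi_{j-1}(S')/\lambda_j},
\end{equation}
where $S'\subset S$ runs over the cosets of $\CF_{\lambda_{j-1}}$ meeting $\Omega$. By the chain rule and Jensen's inequality, $h_j\coloneqq h(\lambda_j)=\phi_j(\CF_{\lambda_j})$. The value is attained by the \emph{Gibbs law} $\nu$, given by $\nu(S'|S)=e^{(\phi_{j-1}(S')-\phi_j(S))/\lambda_j}$. It satisfies
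\begin{equation}\label{gibbs}
\phi(z)-\int_0^\infty\log\nu(z+\CF_\lambda)\,d\lambda=h(\infty)\qquad(z\in\Omega).
\end{equation}

\begin{lemma}\label{lowering}
If $\phi(0)$ is lowered by $\gamma\ge0$, then $h_j$ is lowered by an amount $\Gamma_j(h)\in[0,\gamma]$. The function $\Gamma_j$ depends only on $h_0$, $\gamma$ and the grid. It is a series, with non-negative coefficients, of terms $\exp(-\alpha_1h_1-\dots-\alpha_jh_j)$ with all $\alpha_i\ge0$.
\end{lemma}

\begin{proof}
Only the term of \eqref{rec} containing $0$ changes. So $p_j=1-e^{-\Gamma_j/\lambda_j}$ satisfies
\[
p_1=e^{(h_0-h_1)/\lambda_1}(1-e^{-\gamma/\lambda_1}),\qquad p_{j+1}=e^{(h_j-h_{j+1})/\lambda_{j+1}}\big(1-(1-p_j)^{\lambda_j/\lambda_{j+1}}\big).
\]
For $0<\rho\le1$, the Taylor series of $1-(1-p)^\rho$ and $-\log(1-p)$ have non-negative coefficients and no constant term. As $1/\lambda_j\ge1/\lambda_{j+1}$, induction shows that $e^{h_j/\lambda_j}p_j$ is a series of the stated form. Hence so is $\Gamma_j$.
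\end{proof}

Let $0\le y'\le y$, and take $h_0=y\log4$ and $\gamma=y\log\big(4/(2+2^{y'/y})\big)\in[0,y]$. For a profile $k$ with $k(0)=h_0$, let $\CJ k$ equal $y'\log2$ for $\lambda<y$, and $k-\Gamma(k)$ for $\lambda\ge y$. The series also define $\CJ$ on any larger function on the grid. By the lemma, $\CJ$ is increasing, and
\begin{equation}\label{concave}
\CJ(k+a+b)+\CJ k\le\CJ(k+a)+\CJ(k+b)
\end{equation}
for all non-negative functions $a,b$ vanishing at $0$.

For a finite set $\CK$, let $\V_\CK=\R^\CK/\R\one$, and let $\CQ$ be the image in it of $\{0,1\}^\CK$. On a subspace $V$ we always use $\Omega=V\cap\CQ$. Suppose that $\CK$ is partitioned into non-empty sets $\CK_0,\CK_1$, and that $V$ contains $\mathbf e=\one_{\CK_1}$. Let $z\mapsto z^i$ be restriction to $\CK_i$, and let the image $V^i$ of $V$ carry a filtration $\CF^i$ whose weights are at least $y$. Their \emph{join} with weight $y$ is given by $\CF_\lambda=0$ for $\lambda<y$, and
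\begin{equation}\label{join}
\CF_\lambda=\sum_{\alpha,\beta\ge0,\ \alpha+\beta=\lambda}\{z\in V:z^0\in\CF^0_\alpha,\ z^1\in\CF^1_\beta\}\qquad(\lambda\ge y).
\end{equation}
The next lemma says that linear dependence between the two halves gives no advantage.

\begin{lemma}\label{joining}
The join is a filtration of degree $\deg\CF^0+\deg\CF^1+y$. Let $h^i$ be the profile of $\CF^i$ for a potential $\phi^i+y\log2\cdot\one_{\{0\}}$, and let $h$ be the profile of the join for the potential $\phi^0(z^0)+\phi^1(z^1)+y'\log2\cdot\one_{\{0\}}(z)$. Then
\[
h(\infty)\le h^0(\infty)+h^1(\infty).
\]
If $\phi^0=\phi^1=0$, then $h\le\CJ(h^0+h^1)$, with equality when $V=\V_\CK$.
\end{lemma}

\begin{proof}
Any two chains of subspaces have a common adapted basis. Choose one for the preimages of $\CF^0$ and $\CF^1$ in $V$, and let its $l$th vector enter them at $\alpha_l\ge0$ and $\beta_l\ge0$. The only basis vector with $\alpha_l=\beta_l=0$ is a multiple of $\mathbf e$. The join gives it weight $y$, and gives the others weights $\alpha_l+\beta_l$. This proves the first claim.

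Let $z_l$ be the coordinates of a random $z$. The function $(\alpha_l)\mapsto\int_0^\infty\HH((z_l)_{\alpha_l>\lambda})\,d\lambda$ is the Lov\'asz extension of a submodular function. It is therefore convex \cite{lovasz} and, being homogeneous, subadditive. Consider the image $\overline\Omega$ of $\Omega$ in $V/\R\mathbf e$, with the induced filtration and the sum of the two potentials on $V^0$ and $V^1$. Since $z\in\CF_\lambda$ implies $z^i\in\CF^i_\lambda$, its profile is at most $h^0+h^1$. If $V=\V_\CK$, then $\overline\Omega$ and its filtration are products, and independent $z^0,z^1$ give equality.

A fibre of $\Omega\to\overline\Omega$ has at most $1$, $2$ or $3$ elements, according as none, one or both of $z^0,z^1$ vanish. There is equality if $V=\V_\CK$. The conditional entropy in a fibre carries weight $y$. Maximizing within each fibre thus produces a potential on $\overline\Omega$ which is at most the above sum of potentials, lowered by $\gamma$ at $0$; again there is equality if $V=\V_\CK$. The claims follow from Lemma \ref{lowering} and the monotonicity of $\CJ$.
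\end{proof}

For a weighted tree $\CA$, set $y_{u^-}=0$ when $u$ is the root. Define $h_u^\CA=y_{u^-}\log2$ at each leaf, and $h_u^\CA=\CJ(h_{u0}^\CA+h_{u1}^\CA)$ at each node, with $(y,y')=(y_u,y_{u^-})$. The case of equality in Lemma \ref{joining} shows that
\begin{equation}\label{tree-value}
\Phi(\CA)=h^\CA_{\rm root}(\infty),\qquad\text{and we have}\qquad h_u^\CA(\infty)\ge h_{u0}^\CA(\infty)+h_{u1}^\CA(\infty)-y_u.
\end{equation}
For a leaf $v$ of $\CA$ with a weight $y_v\ge y_{v^-}$, put $\partial_v(\CA)=\Phi(\CA\cup\{v\})-\Phi(\CA)$. Call a node or leaf \emph{free} if $z$ is constant on the leaves under it.

\begin{lemma}\label{tree}
\begin{itemize}
\item[(i)] If $\CA\subset\CA'$ and $v$ is a leaf of both, then $\partial_v(\CA)\ge\partial_v(\CA')$.
\item[(ii)] With $\rho=y_{v^-}/y_v$, we have $\log(1+2\cdot2^{-\rho})\le\partial_v(\CA)/y_v\le\log(1+2(2/3)^\rho)$.
\item[(iii)] Reveal the $X_v$ in order of decreasing weight, children before parents. Under the Gibbs law, given the earlier variables, $X_v$ is determined if neither child is free, and is uniform on two consecutive integers if exactly one is free. If both are free, it takes the values $0,1,-1$ with probabilities proportional to $e^{D/y_v},1,1$, where $0\le D\le y_{v^-}\log2$.
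\end{itemize}
\end{lemma}

\begin{proof}
Adding a node does not decrease any $h_u$. For distinct leaves $v,w$ of $\CA$, we claim that
\[
h_u^{\CA\cup\{v,w\}}+h_u^\CA\le h_u^{\CA\cup\{v\}}+h_u^{\CA\cup\{w\}}.
\]
This is an equality unless $u$ is a common ancestor of $v$ and $w$. For common ancestors it follows by induction from \eqref{concave} and monotonicity. Adding the nodes of $\CA'\setminus\CA$ one at a time gives (i).

In the order of (iii), $\Phi$ is the maximum of $\sum_vy_v\HH(X_v\,|\,\text{earlier variables})$, which we compute by backward induction. The best total for the remaining steps depends only on which of the completed branches are free. Suppose that the branch at $v$ is complete but that at $p=v^-$ is not, and let $D$ be the loss in this total when $v$ is changed from free to not free. We claim that
\[
y_p\log(3/2)\le D\le y_p\log2.
\]
Just before step $p$, we have $D=y_p\log2$ if the sibling of $v$ is not free, and $D=y_p\log(1+e^{D'/y_p}/2)$ if it is. Here $D'\in[0,y_p\log2]$ is the corresponding loss for $p$, and is $0$ at the root. Each earlier step has the form \eqref{rec}, which preserves upper and lower bounds on differences. This proves the claim, and (iii) follows. Turning a leaf $v$ into a node adds $y_v\log(1+2e^{-D/y_v})$ to the total at its step, which gives (ii) in the same way.
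\end{proof}

When $\delta>0$ and $\kappa\le1$, the equation $1/\kappa=\log(1+2e^{-\ell})$ gives
\begin{equation}\label{numerics}
\delta<0.0987,\qquad\ell<0.152,\qquad3\delta/2\le\ell\le2\delta.
\end{equation}
By (ii), $\kappa\partial_v\le y_v$ when $y_v/y_{v^-}=\ell^{-1}\log(3/2)$, and $\kappa\partial_v\ge y_v$ when $y_v/y_{v^-}=\ell^{-1}\log2$. In particular, complete binary trees with the latter ratio are admissible. Also, a tree with at least $2^{d+1}$ nodes has at least $2^d$ nodes of depth at least $d$. If $\zeta_-$ and $\zeta_+$ are the two fractions in \eqref{zeta-bounds}, it follows that
\begin{equation}\label{m-crude}
\tfrac12K^{\zeta_-}\le m(K)\le4K^{\zeta_+}\le4K^{0.42}.
\end{equation}

\section{An upper bound for clusters}

From now on $3/4\le\kappa\le1$, probabilities refer to $\P_\kappa$, and $C_0$ is a sufficiently large absolute constant.

A \emph{cluster} in $(0,T]$ is a family $\CK$ of distinct subsets of $\{1,\dots,N(T)\}$ whose sums $\sum a_i$ lie in an interval of length $1$. The \emph{row} $z_i\in\CQ\subset\V_\CK$ records which members contain $i$. Split the family at the largest index on which its members disagree, and repeat within each part. This gives a tree whose leaves are the members. Let $\CK_v$ be the subfamily at $v$, let $i_v$ be the index at which it splits, and put $c_v=\lceil t_{i_v}\rceil$. For a leaf put $i_v=c_v=0$. After its common indices are removed, $\CK_v$ is a cluster in $(0,c_v]$.

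We need a version of the entropy condition of \cite{FGK} (see also \cite{HZ}) that is uniform in $|\CK|$. Condition on cell counts with $n=N(T)\le2T$, and put $\tau_i=\lceil t_i\rceil-\lceil t_{i-1}\rceil$, where $t_0=0$. A \emph{test} at scale $T$ consists of a set $\CK$ with $k\le T$ elements, two decreasing chains of subspaces $F_i\subset V_i\subset\V_\CK$ $(1\le i\le n)$, and probability measures $\nu_i$ on $V_i\cap\CQ$. It \emph{holds with error $E$} if every cluster in $(0,T]$ indexed by $\CK$, with $\operatorname{span}(z_i,\dots,z_n)=V_i$ for all $i$, satisfies
\begin{equation}\label{test}
-\sum_i\log\nu_i(z_i+F_i)\ge\sum_i\tau_i\dim(V_i/F_i)-E.
\end{equation}

\begin{lemma}\label{coding}
For $T\ge2$, a given test fails with probability at most $2^{k^2}T^{O(k)}e^{-E}$.
\end{lemma}

\begin{proof}
Call $i$ a pivot if $V_i\ne V_{i+1}$, where $V_{n+1}=0$. The rows at the pivots can be chosen in at most $2^{k^2}$ ways. At most $\exp(\sum\tau_i\dim(V_i/F_i)-E)$ sequences of cosets $z_i+F_i$ violate \eqref{test}, because their probabilities sum to at most $1$. Fix these choices, and take representatives $\bar z_i\in V_i\cap\CQ$ of the cosets, with $\bar z_i=z_i$ at the pivots.

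Identify $\V_\CK$ with $\R^{k-1}$ by subtracting the first coordinate. For a cluster we have $\|\sum a_iz_i\|_\infty\le1$, and $\bar z_i-z_i\in F_i$. In an orthonormal basis of $V_1$ adapted to the $F_i$, the vector $\sum a_i\bar z_i$ therefore lies in a fixed box of volume $T^{O(k)}\exp(\sum\tau_i\dim F_i)$. The pivot rows are a basis of $V_1$ consisting of integer vectors. So, given the other $a_i$, this vector has density at most $e^k\exp(-\sum\tau_i\dim V_i)$ on $V_1$. Multiplying the bounds proves the lemma.
\end{proof}

Call an integer $T$ \emph{$E$-regular} if $|N(j)-\kappa j|\le E$ for all integers $j\le T$, and the $O(T^2)$ tests with $k\le3$, $F_i=0$, $V_i$ spanned by elements of $\CQ$ and $\nu_i$ uniform hold with error $E$. For $E\le T$, this fails with probability $\ll T^Ce^{-cE^2/T}$.

Suppose that $w$ is a child of a node $v$ in a cluster, and that $c_v$ is $E$-regular. Take two members separated at $w$ (one member, if $w$ is a leaf), and another from the sibling of $w$. Then \eqref{test} reads $i_v\log3+i_w\log(7/3)\ge c_v+c_w-E$. Hence
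\begin{equation}\label{three}
0.152\,c_w\le\delta c_v+3E.
\end{equation}
For a leaf $w$, this is the first moment argument of Erd\H os and Hall \cite{EH}.

Call $T$ \emph{regular} if it exceeds a large absolute constant and is $\sqrt T\log T$-regular. When $\delta>0$ and $T\ge\delta^{-C_0}$, we also require the tests described in Step 2 below to hold with error $T^{0.95}$. Those tests have $k\le T^{0.45}$, and form a family of size $\exp(O(T^{0.9}))$ determined by the cell counts. Thus
\begin{equation}\label{irregular}
\P(T\text{ is not regular})\ll e^{-c\log^2T}.
\end{equation}

\begin{proposition}\label{cluster-up}
Let $\delta>0$ and $\delta^{-C_0}\le g\le T$, with $T$ an integer. If all integers in $[g,T]$ are regular, then every cluster in $(0,T]$ has fewer than $m(CT/g)$ nodes with $c_v\ge g$. Here $C$ is absolute.
\end{proposition}

\begin{proof}
By discarding members we may assume that all nodes have $c_v\ge g$. We use induction on their number. The inductive hypothesis for the children of $u$, with \eqref{m-crude}, gives $|\CK_u|\le c_u^{0.45}$ for every node $u$, provided that $C_0$ is large in terms of $C$. By \eqref{three},
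\begin{equation}\label{decay}
c_v\le7\delta\,c_{v^-}<0.7\,c_{v^-}.
\end{equation}

Take any subtree $\CT$, and any weights on it with $1\le y_v/y_{v^-}\le\ell^{-1}\log2$. Put $\CA_i=\{v\in\CT:i_v\ge i\}$ for $1\le i\le i_{\rm root}$. In Steps 1 and 2 we prove that
\begin{equation}\label{key}
\sum_i\Phi(\CA_i)\ge\sum_{v\in\CT}y_v\big(c_v-O(c_v^{0.999})\big).
\end{equation}
For this purpose keep just one member under each leaf of $\CT$. We may also round each $y_v$ up to $\lceil\lg c_v\rceil+1$ significant binary digits. This changes both sides by $O(\sum y_v)$, and leaves $1\le y_v/y_{v^-}\le1/(2\delta)$.

\medskip\noindent\emph{Step 1: building filtrations.}
Put $\Lambda_u=y_uc_u^{0.01}$, and let $\Lambda_{u^-}=0$ at the root. Fix $i$. Let $V_i^u$ be spanned by the restrictions to $\CK_u$ of the rows $z_j$ with $j\ge i$; it is zero unless $u\in\CA_i$. Working upwards from the leaves, we define a filtration $\CF_i^u$ and a potential $\phi_i^u$ on this space. Both are trivial if $u\notin\CA_i$.

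Once they are defined at $u$, let $\nu_i^u$ be the Gibbs law for $\phi_i^u+y_{u^-}\log2\cdot\one_{\{0\}}$. The profile and value at $u$ refer to this potential. To \emph{truncate} at $u$, we reduce all weights above $\Lambda_{u^-}$ to $\Lambda_{u^-}$, and add to $\phi_i^u$ the function
\[
\psi_i^u(z)=-\int_{\Lambda_{u^-}}^\infty\log\nu_i^u(z+\CF^u_{i,\lambda})\,d\lambda.
\]
By \eqref{gibbs} and the non-negativity of relative entropy, this does not increase the value. For $u\in\CA_i$, let $\CF_i^u$ be the join, with weight $y_u$, of the truncated filtrations of its children. Let $\phi_i^u$ be the sum of their truncated potentials. All weights of $\CF_i^u$ are at most $2\Lambda_u$.

Suppose that $\lceil t_i\rceil\ge c_u^{0.999}$. By \eqref{decay}, the nodes of $\CA_i$ under $u$ extend to a depth $d$ with $(7\delta)^{-d}\le c_u^{0.001}$. Since $\delta^{-1}\le(7\delta)^{-7}$, their total weight is at most $2y_u\delta^{-d}\le\Lambda_u$. The same applies to the descendants of $u$, so truncation has no effect strictly below $u$. By Lemma \ref{joining}, the profile at $u$ is then at most $h_u^{\CA_i}$. At every other node, the value is at most the sum of the values at the children. Using \eqref{tree-value}, and \eqref{gibbs} at the root, we conclude that
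\begin{equation}\label{pointwise}
\sum_u\psi_i^u(z_i)\le\Phi(\CA_i)+\sum_{u:\ \lceil t_i\rceil<c_u^{0.999}}y_u.
\end{equation}
The last term sums over $i$ to $O(\sum y_uc_u^{0.999})$. Keeping track of degrees, we also have
\begin{equation}\label{degree}
\sum_u\int_{\Lambda_{u^-}}^\infty\dim(V_i^u/\CF^u_{i,\lambda})\,d\lambda=\sum_{v\in\CA_i}y_v.
\end{equation}

\medskip\noindent\emph{Step 2: applying the tests.}
By \eqref{join} and induction, $\CF^u_{i,\lambda}$ decreases with $i$. So for each node $u$ and each $\lambda$, the sequence $(V_i^u,\CF^u_{i,\lambda},\nu_i^u)_i$ is a test. We regard it as a test at scale $c_p$, where $p=u^-$, or $p=u$ at the root.

Put $k=|\CK_p|\le c_p^{0.45}$. Given the cell counts, the test is determined by the following data: the shape of the tree under $p$; its indices $i_v$; its rounded weights, up to a common power of $2$; the pivots and pivot rows of $(V_i^u)_i$; and the position of $\lambda$ among the at most $k^2$ weights of the $\CF_i^u$. Such data can be chosen in $\exp(O(c_p^{0.9}))$ ways, and all the resulting tests are included in the definition of regularity.

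We may therefore integrate \eqref{test}, with error $c_p^{0.95}$, over $\Lambda_{u^-}\le\lambda\le2\Lambda_u$. The integrated error is at most $2\Lambda_uc_p^{0.95}\le y_pc_p^{0.999}$. Sum over $u$, and use \eqref{pointwise}, \eqref{degree} and $\sum_{i\le i_v}\tau_i=c_v$. This proves \eqref{key}.

\medskip\noindent\emph{Step 3: choosing the weights.}
Insert the nodes in order of decreasing $i_v$, and let $\partial_v\in[0,y_v\log3]$ be the increase in $\Phi$ when $v$ is inserted. At the root, $\partial_v=y_v\log3$. Since $\sum_i\Phi(\CA_i)=\sum_vi_v\partial_v$, regularity and \eqref{key} give
\begin{equation}\label{key2}
\sum_{v\in\CT}c_v(y_v-\kappa\partial_v)\le O\Big(\sum_{v\in\CT}y_vc_v^{0.999}\Big).
\end{equation}
On the whole tree, give the root weight $1$. By the intermediate value theorem and the remark after \eqref{numerics}, we can choose the later weights in turn so that $\kappa\partial_v=y_v$ and $\log(3/2)\le\ell y_v/y_{v^-}\le\log2$. By Lemma \ref{tree}(i), the resulting tree is admissible.

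Let $Y(s)=\sum_{c_v\ge s}y_v$, and let $E=s_0Y(s_0)$ be the maximum of $sY(s)$ for $s\ge g$. It is enough to show that $E\ll T$. By dyadic summation, $\sum y_vc_v^{0.999}\ll Eg^{-0.001}$. If $c_{\rm root}<1.4s_0$, then $Y(s_0)=1$ by \eqref{decay}, and we are done. Otherwise consider the nodes with $s_0\le c_v<1.4s_0$. Their total weight is at least $2E/(7s_0)$, and their parents satisfy $c_{v^-}>1.4s_0$.

Apply \eqref{key2} to $\CT=\{v:c_v\ge s_0\}$, after lowering the weight of each of these nodes to $y_{v^-}\ge2\delta y_v$. By Lemma \ref{tree}(ii), each contributes at least $(1-\log(7/3))s_0y_{v^-}$ to the left side. The root contributes $-\delta c_{\rm root}$, and the other nodes contribute nothing. So $\delta E\ll\delta T+Eg^{-0.001}$, and $E\ll T$ because $g\ge\delta^{-C_0}$.
\end{proof}

\section{Construction of clusters}

Our first lemma is a quantitative form of the argument of Maier and Tenenbaum \cite{MT}.

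\begin{lemma}\label{MT}
Let $h$ be a large integer and $\CL=\log h$. Suppose that either
\[
\text{\rm(a) }\ T=\lceil h^2\CL^{20}\rceil\text{ and }|\delta|\le1/T,\qquad\text{or}\qquad\text{\rm(b) }\ \delta\ge1/h\text{ and }T=\lceil\delta^{-1}h\CL^{20}\rceil.
\]
With probability $1-O(\CL^{-2})$, for every $z\in[-1,1]$ there are $h$ linearly independent vectors $\xi\in\{0,\pm1\}^{N(T)}$ with $|\xi\cdot\mathbf a-z|\le e^{-h}$.
\end{lemma}

\begin{proof}
We may discard events of probability $O(\CL^{-2})$. Put $U(j)=N(j)\log3-j$ and $H=h\CL^7$. We may assume that no cell up to $T$ has more than $\CL$ points, and that $U$ reaches $2H$ before time $T/2$. In case (b) the latter follows from Chebyshev's inequality. In case (a) it follows from the standard bound $O(H/\sqrt T)$ for the probability that the centred walk $U(j)-\delta j$ stays below $2H+1$.

For integers $l\in[H,2H]$, let $j_l$ be the first time at which $U\ge l$, stopped at $T$. Since $\E e^{U(1)}\ge e^{1/2}$, optional stopping gives $\E\sum_{i\le j_l}e^{U(i)}\ll\E e^{U(j_l)}\ll e^l$. In the last step we used that a Poisson variable $Z$ satisfies $\E[3^{Z-b}\,|\,Z\ge b]\le\E3^Z$ for integers $b\ge0$. Each time is $j_l$ for only $O(\CL)$ values of $l$. By Markov's inequality we may therefore assume that $\gg H/\CL$ integers $j\le T/2$ satisfy
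\[
U(j)\ge H,\qquad\sum_{i\le j}e^{U(i)-U(j)}\le\CL^2.
\]

Let $S_j$ be the set of points within $e^{-h}/2$ of some $\xi\cdot\mathbf a$ with $\xi\in\{0,\pm1\}^{N(j)}$. Call $j$ \emph{rich} if $|S_j|\ge\CL^{-4}e^j$ and $S_j\subset[-2\CL e^j,2\CL e^j]$. Given the cell counts, apply Lemma \ref{moment} at each of the above times, with $q=2$, $w$ uniform and $F=e^h\one_{[-e^{-h}/2,e^{-h}/2]}$. This gives $\E|S_j|^{-1}\le\E\int f^2\ll\CL^2e^{-j}$. So we may assume that $\gg H/\CL$ integers $j\le T/2$ are rich.

Now fix $z$, put $d=\lceil\log\CL\rceil+3$, and reveal the cells in order, without any conditioning on the counts. If $j$ is rich, then with conditional probability $\gg\CL^{-5}$ the cell $j+d$ contains two values $a,a'$ with $z-a+a'\in S_j$. By Chernoff's bound, the probability of $\gg H/\CL$ rich times but fewer than $h$ such successes is at most $e^{-2h}$. Different successes give vectors with different highest cells, and these are independent. A union bound over a net of $z$ with spacing $e^{-h}$ completes the proof.
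\end{proof}

In the construction, the choices available for one relation depend on the relations already found, and so on $\mathbf a$. We therefore need a statement that holds for all possible choices at once. Its proof combines a concentration bound with the Fourier decay of a sparse factor, an idea used for Bernoulli convolutions by Shmerkin \cite{shmerkin}.

\begin{lemma}\label{equation}
Let $\delta>0$, and let $T\ge\delta^{-C_0}$ be an integer. With probability $1-O(\log^{-2}T)$, the Poisson process has the following property.

Let $\xi_1,\dots,\xi_{N(T)}$ be any independent random variables on an auxiliary space. Suppose that each is supported on a set of consecutive elements of $\{-1,0,1\}$, with atoms of mass at least $1/4$, and that
\begin{equation}\label{supply}
\sum_{s<t_i\le T}\HH(\xi_i)\ge T-s-T^{0.95}\qquad(s=0,1,\dots,T).
\end{equation}
Take any collection of at most $T^{0.01}$ sequences of functions $f_i:\{0,\pm1\}\to[0,2]$. Then there are $x_i\in\{0,\pm1\}$, vanishing for $t_i>T+2T^{0.97}$ but not for all $t_i>T$, such that $|\mathbf x\cdot\mathbf a|\le1/T$, such that $x_i$ lies in the support of $\xi_i$ for $t_i\le T$, and such that each sequence satisfies
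\begin{equation}\label{drift}
\Big|\sum_{s<t_i\le T}\big(f_i(x_i)-\E f_i(\xi_i)\big)\Big|\le T^{0.9}\qquad(s=0,1,\dots,T).
\end{equation}
\end{lemma}

\begin{proof}
Put $T_1=T+\lceil T^{0.97}\rceil$, and let $\xi_i$ be uniform on $\{0,\pm1\}$ for $T<t_i\le T_1$. Condition on cell counts with $|N(j)-\kappa j|\le T^{0.54}$ for $j\le T_1$. Round the given probabilities and function values to multiples of $1/(4T^2)$, preserving the supports and the bound $1/4$. This changes \eqref{supply} and \eqref{drift} by $O(1)$. There are now at most $\exp(T^{1.01})$ choices for the laws, and at most $\exp(T^{1.02})$ for the laws and functions together.

\medskip\noindent\emph{Concentration.}
Divide the indices into residue classes modulo $\lceil T^{0.1}\rceil$. In each class, keep only the outcomes for which the sum of $-\log\P(\xi_i=x_i)$ over the points of the class in $(s,T]$ is within $T^{0.8}$ of its mean, for every $s$. By Hoeffding's inequality this removes mass at most $e^{-T^{0.69}}$. Let $\nu_l$ be the resulting measure for $\sum\xi_ia_i$ over the $l$th class. Let $\mu$ be the convolution of all the $\nu_l$, and $\mu^{(l)}$ the convolution with $\nu_l$ omitted.

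For $T\le s\le T_1$, the points of $(s,T_1]$ outside one class have entropy at least $(1+\delta/2)(T_1-s)-T^{0.55}$. For $s<T$, the surplus $\delta T^{0.97}/2$ covers the loss $T^{0.95}$ in \eqref{supply}, as well as the losses $O(T^{0.9})$ from the omitted class and the tolerances. So for $\mu^{(l)}$ we have $\fm_i\le\exp(\lceil t_i\rceil-T_1+T^{0.55})$ in Lemma \ref{moment}. Taking $q=\lceil\sqrt T\rceil$, we find that
\begin{equation}\label{conc}
Q(\mu^{(l)})\le\exp(-T_1+T^{0.6})
\end{equation}
outside an event of probability $\exp(-T^{1.1}/2)$. We may thus assume \eqref{conc} for all laws and all $l$.

\medskip\noindent\emph{Fourier decay.}
Let $\eta$ be a small constant, and let $\|\cdot\|$ denote distance to the nearest integer. We may assume that, for all integers $u\in[T^{0.8},T_1]$ and all $e^{u-T_1}\le|\tau|\le e^{4u-T_1}$, at most $u/4$ points of $(T_1-u,T_1]$ have $\|\tau a_i\|\le\eta$. Indeed, for one $\tau$, and with $2\eta$ in place of $\eta$, this fails with probability at most $4^u(C\eta)^{u/4}$, and a net of $O(e^{4u}/\eta)$ frequencies suffices. By the entropy bounds above, at least $u/2$ of the $\xi_i$ in this range are non-constant. So some class has $\gg T^{0.7}$ non-constant $\xi_i$ with $\|\tau a_i\|>\eta$, and $\min_l|\widehat\nu_l(\tau)|\le2e^{-T^{0.69}}$.

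Put $F=T\one_{[0,1/T]}$, $f=F*\mu$ and $R=\exp(T_1-2T^{0.8})$, and let $|z|\le R$. At frequencies below the range just treated we have $|1-e^{2\pi i\tau z}|\ll e^{-T^{0.8}}$, and above it we use $|\widehat F(\tau)|\le T/|\tau|$. Plancherel's theorem and \eqref{conc} give
\[
\|f-f(\cdot+z)\|_2^2\ll e^{-T^{0.69}}\sum_l\|F*\mu^{(l)}\|_2^2+T^2e^{-3T_1}\ll e^{-T_1-T^{0.68}}.
\]
As $f$ is supported in $[-3Te^{T_1},3Te^{T_1}]$, it follows that $\|f-f(\cdot+z)\|_1\le e^{-T^{0.67}}$.

Remove from $f$ the outcomes that violate \eqref{drift} with $T^{0.9}/2$ on the right. Their mass is at most $e^{-cT^{0.8}}$. Let $f^*$ be what remains, and $S=\{f^*>0\}$. Then $\int f^*\ge1/2$ and $\int f^*(u)\one_{u+z\notin S}\,du\le2e^{-T^{0.67}}$. Averaging over $z$, we find $u_0\in S$ with
\begin{equation}\label{cover}
\big|[u_0-R,u_0+R]\setminus S\big|\le Re^{-T^{0.66}}.
\end{equation}

\medskip\noindent\emph{Hitting $S$.}
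Fix the points up to $T_1$. Put $T_2=T_1+\lceil2\log T\rceil$ and $h=\lceil T^{0.85}\rceil$. Apply Lemma \ref{MT}(b) to the cells after $T_2$; it uses a block of at most $T^{0.9}$ cells. With probability $1-O(\log^{-2}T)$, the block has at most $T$ points, and for every $u_0$ it supports $h$ independent vectors $\xi$ with $|\xi\cdot\mathbf a+u_0|\le e^{T_2-h}\le R/2$.

Cut the range of values of each cell of the block into intervals of length $\asymp R/T^2$, and condition on the interval containing each $a_i$. Suppose that this information is compatible with the event just described. Then for each $S$ we can choose $h$ independent vectors, using only this information, with $-\xi\cdot\mathbf a\in[u_0-R,u_0+R]$. The $a_i$ are still independent, with densities $O(T^2/R)$. Integrating over a non-singular minor and using \eqref{cover}, we see that all $h$ values miss $S$ with probability at most $(CT^2e^{-T^{0.66}})^h\le\exp(-T^{1.5})$. So we may assume that, for every choice of laws and functions, some $-\xi\cdot\mathbf a$ lies in $S$. This gives $\mathbf x$.
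\end{proof}

\begin{proposition}\label{cluster-low}
Let $\delta>0$, $g\ge\delta^{-C_0}$ and $K\ge1$. With probability $1-O(1/\log g)$, the $a_i$ with $g<t_i\le3Kg/\delta$ have at least $m(K)/2$ subsets whose sums differ by at most $4/g$.
\end{proposition}

\begin{proof}
Take an admissible tree with $m(K)$ leaves and weight at most $K$, and order its nodes by decreasing weight. For a subtree $\CA$, let $\eta_v(\CA)$ be the entropy of $X_v$ given the earlier variables, under the Gibbs law of $\CA$. Thus $\sum_{v\in\CA}y_v\eta_v(\CA)=\Phi(\CA)$.

In Lemma \ref{tree}(iii) we have $D/y_v\le1.71\ell$. The three-point laws there have atoms between $1/4$ and $1/2$, and entropy at least $\log3-(D/y_v)^2/8$. A child that belongs to $\CA$ is free with probability at most $1/2$, and then $\eta_v\le\frac12\log6$. By \eqref{numerics},
\begin{equation}\label{rates}
\delta/2\le\kappa\eta_v(\CA)-1\le\delta\ \text{ if $v$ has no child in }\CA,\qquad\kappa\eta_v(\CA)-1\le-0.1\ \text{ otherwise}.
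\end{equation}

\medskip\noindent\emph{Step 1: choosing the scales.}
Given numbers $d_v\ge0$, define $c_v=c_v'+d_v$, where $c_v'$ is the largest of $g$ and the $c_w$ for those children $w$ of $v$ that are nodes. Put $\CA(t)=\{v:c_v\ge t\}$ and
\[
\sigma_v(s)=\int_s^{c_v}\big(\kappa\eta_v(\CA(t))-1\big)\,dt\qquad(g\le s\le c_v).
\]
The function $\sigma_v(g)-g-3c_v^{0.999}$ is continuous in $(d_w)$. By \eqref{rates} it is negative when $d_v=0$, and positive when $d_v$ is large in terms of bounds for the $d_w$ below $v$. The Poincar\'e--Miranda theorem \cite{miranda} states that a continuous map on a box has a zero if each coordinate has opposite signs on the corresponding pair of faces. So we can arrange that $\sigma_v(g)=g+3c_v^{0.999}$ for all $v$. Then
\begin{equation}\label{tent}
\sigma_v(s)\ge\tfrac\delta2(c_v-s)\quad(s\ge c_v'),\qquad\sigma_v(s)\ge g+3c_v^{0.999}+\tfrac1{10}(s-g)\quad(s\le c_v').
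\end{equation}
In particular $\delta(c_v-c_v')\ge\sigma_v(c_v')\ge c_v'/10$, so $c_v\ge2c_v'$.

Let $E=\sum y_v\sigma_v(g)$. We have
\[
\sum_{v\in\CA(s)}y_v\sigma_v(s)=\int_s^{c_{\rm root}}\Big(\kappa\Phi(\CA(t))-\sum_{v\in\CA(t)}y_v\Big)dt,
\]
and the integrand is at least $\delta$ by admissibility. So the left side is at most $E$, and \eqref{tent} gives $\sum_{c_v\ge2s}y_v\ll E/(\delta s)$ for $s\ge g$. By dyadic summation, $E\le Kg+O(Eg^{-0.001}/\delta)$. Hence $E\le2Kg$, and $c_{\rm root}\le g+E/\delta\le3Kg/\delta$.

\medskip\noindent\emph{Step 2: solving the relations.}
Say that $v$ is \emph{live} at $t$ if $\max\{g,c_v^{0.999}\}<t\le c_v$. The nodes live at $t$ fall into connected components. Each component contains all nodes of $\CA(t)$ below its members. Call two nodes \emph{neighbours} if they share a component at some $t$. A neighbour $w$ of $v$ has $c_w>c_v^{0.999}$, and lies under the highest ancestor $u$ of $v$ (possibly $v$ itself) with $c_u\le c_v^{1.002}$. As the scales at least double along each edge, $v$ has at most $2c_v^{0.003}$ neighbours.

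We may assume that $|N(t)-\kappa t|\le t^{0.6}$ for all $t\ge g$. Put $T_v=\lfloor c_v-3c_v^{0.97}\rfloor$. Call $v$ \emph{good} if the property of Lemma \ref{equation} holds for $T=T_v$, and
\[
\Big|\sum_{s<t_i\le c_v}\eta_v(\CA(t_i))-\kappa\int_s^{c_v}\eta_v(\CA(t))\,dt\Big|\le c_v^{0.6}\qquad(g\le s\le c_v).
\]
By Kolmogorov's inequality, $v$ is good with probability $1-O(\log^{-2}c_v)$.

We go through the nodes in order. At $v$ we choose, for every $i$, a value $x_i$ for $X_v$ in the $i$th row, compatible with the values below $v$. For $t_i>T_v$ both children are free and any value is allowed; we take $0$ when $t_i>c_v$. For $t_i\le T_v$ we define a variable $\xi_i$. If $v$ is not live at $t_i$, it is a constant compatible value, equal to $0$ when $t_i\le g$. If $v$ is live, it has the law of $X_v$ under the Gibbs law of $\CA(t_i)$, given the values already chosen in its component in the $i$th row. This is a mixture of laws of one type from Lemma \ref{tree}(iii), so its atoms are as Lemma \ref{equation} requires.

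For a node $u$ live at $t_i$, let $P_{u,i}$ be the conditional expectation of the entropy that this rule will give to $X_u$, given the values chosen so far in its component. Since conditioning reduces entropy, initially $P_{u,i}\ge\eta_u(\CA(t_i))$. At the step for $v$ we use one sequence $(f_i)$ for each later neighbour $u$. If $u$ and $v$ share a component at $t_i$, then $f_i(x)$ is the value of $P_{u,i}$ that results from a compatible choice $x_i=x$; in all other cases $f_i(x)=0$. In the first case the current value of $P_{u,i}$ is $\E f_i(\xi_i)$.

We shall always choose $x_i$ in the support of $\xi_i$, and so that \eqref{drift} holds. Hoeffding's inequality shows that this is possible. Including the points above $T_v$, the step for $v$ then changes the sum of $P_{u,i}$ over any interval of cells by $O(c_v^{0.97})$. All the steps before $u$ together change it by $O(c_u^{0.98})$.

We check \eqref{supply} when $v$ is good. For $s\ge c_v/2$, each $\HH(\xi_i)$ in the sum is at least $1/\kappa$, which is enough. For $s<c_v/2$, put $s'=\max\{s,g,c_v^{0.999}\}\le c_v/2$. By what we have just shown,
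\[
\sum_{s<t_i\le T_v}\HH(\xi_i)\ge c_v-s'+\sigma_v(s')-O(c_v^{0.98}).
\]
Either case of \eqref{tent} gives $\sigma_v(s')\ge s'-s+c_v^{0.999}$, so \eqref{supply} holds. At good nodes we may therefore take $\mathbf x$ from Lemma \ref{equation}.

The completed rows define a set of indices for each leaf, where constant rows are taken to be zero. At a good node $v$, the sums at the leftmost leaves under $v0$ and $v1$ differ by at most $2/c_v$. Also, some row with $t_i>T_v$ separates all leaves under $v0$ from all leaves under $v1$. So the leaves whose ancestors are all good give distinct sets, with sums within $2/g$ of the sum at the leftmost leaf of the tree. A given leaf has an ancestor that is not good with probability $\ll\sum_{j\ge1}\log^{-2}(2^jg)\ll1/\log g$. Markov's inequality completes the proof.
\end{proof}

\section{Proof of Propositions \ref{upper} and \ref{lower}}\label{sec:end}

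Families of subsets on disjoint sets of indices can be combined by taking unions. Their sizes multiply, and the diameters of their sets of sums add. This device goes back to Maier and Tenenbaum, and is also used in \cite{FGK,FKT}.

\begin{lemma}\label{power}
For $1/\log3<\kappa\le1$, the limit $\zeta(\kappa)$ exists and satisfies \eqref{zeta-bounds}. Moreover $\delta^{\zeta(\kappa)}\asymp1$ and $m(K)\asymp K^{\zeta(\kappa)}$, uniformly in $\kappa$ and in $K\ge1$.
\end{lemma}

\begin{proof}
Fix $\kappa$ and $K_1,K_2\ge1$, and let $g\to\infty$. By \eqref{irregular}, with probability tending to $1$ all integers at least $g$ are regular. Put $B=\delta^{-C}$ for a large $C$. Apply Proposition \ref{cluster-low} on two consecutive ranges, and bound the product of the two clusters by Proposition \ref{cluster-up}. This gives
\[
m(K_1)m(K_2)\le4m(BK_1K_2).
\]
Next take the cluster from Proposition \ref{cluster-low} with $K=K_1K_2$. Its nodes with $c_v\ge K_2g$ divide it into at most $m(BK_1)$ parts, and each part has at most $m(BK_2)$ members. So
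\[
m(K_1K_2)\le2m(BK_1)m(BK_2).
\]
Thus $2m(B^2K)$ is submultiplicative for $K\ge1$, and $m(K/B)/4$ is supermultiplicative for $K\ge B$. By Fekete's lemma the limit exists, and $m(K/B)/4\le K^{\zeta(\kappa)}\le2m(B^2K)$ in these ranges. Finally \eqref{m-crude} gives \eqref{zeta-bounds}, and with \eqref{numerics} this shows that $B^{\zeta(\kappa)}\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
We first prove the rough bound
\begin{equation}\label{rough}
\|\Delta_T\one_{\CB_T}\|_p\ll_pT^2.
\end{equation}
Let $g$ be the last integer up to $T$ that is not $10^{-4}g$-regular, treating small integers as irregular. By \eqref{three}, $c_w\le0.7c_v$ whenever $w$ is a child of $v$ and $c_v>g$. So a cluster has $O(T^2)$ nodes with $c_v>g$, and $\Delta_T\ll T^2\Delta_g$. A given value of $g$ has probability $O(e^{-cg})$, while \eqref{Q} gives $\|\Delta_g\one_{\CB_g}\|_q\ll_qge^{g/q}$ for each fixed $g$ and every $q$. H\"older's inequality and summation over $g$ give \eqref{rough}.

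Now let $T$ be the last integer up to $s$ that is not regular, and put $s_0=\min\{s,|\delta|^{-C_0}\}$. Consider a cluster in $(0,s]$. If $\delta\le0$, then by \eqref{three} it has no node with $c_v>\max\{T,s_0\}$. If $\delta>0$, it has $O(s^{\zeta(\kappa)})$ such nodes, by Proposition \ref{cluster-up} and Lemma \ref{power}.

Follow a branch down through the nodes with $T<c_v\le s_0$. While $c_v>\delta^{-2}$, \eqref{three} shows that the scale is multiplied by at most $|\delta|^c$ at each step, so there are $O(1)$ such steps. Afterwards the child has $c_w\ll\sqrt{c_v}\log c_v$, so the quantity $\log c_v-\sqrt{\log c_v}$ is at least halved at each step. The branch thus has at most $\lg\Log s_0+O(1)$ of these nodes.

Altogether there are $O(M_\kappa(s))$ nodes with $c_v>T$, whence $\Delta_s\ll M_\kappa(s)\Delta_T$. In the definition of tameness we may therefore take $X_u$ to be $\Delta_u\one_{\CB_u}$ if $u$ is not regular, and $0$ otherwise. The required bounds follow from \eqref{irregular} and \eqref{rough}.
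\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Here constants may depend on $\eps$. Let $g_1$ be a large integer, and put $g_{i+1}=g_i+\lceil(2g_i)^2\log^{20}(2g_i)\rceil$, so that $\log g_i\asymp2^i$. Let $s_1=\min\{s,1/|\delta|\}$. As long as $g_{i+1}\le s_1$, apply Lemma \ref{MT}(a) to the cells in $(g_i,g_{i+1}]$, with $h=2g_i$ and $z=0$. We obtain two subsets whose sums differ by at most $e^{-g_i}$. The probabilities of failure sum to $O(\log^{-2}g_1)$. The product of these pairs is a family of $\gg\Log s_1$ subsets whose sums differ by at most $1/4$. This suffices if $\delta\le0$.

If $\delta>0$, put $g=\max\{g_1,\delta^{-C_0}\}\ge s_1$. When $s<3g/\delta$, Lemma \ref{power} gives $s^{\zeta(\kappa)}\ll1$, and there is nothing more to prove. Otherwise apply Proposition \ref{cluster-low} with $K=\delta s/(3g)$. With probability $1-O(1/\log g_1)$ it supplies $\gg s^{\zeta(\kappa)}$ subsets of the points in $(g,s]$, again by Lemma \ref{power}. Multiplying the two families gives $\Delta_s\gg M_\kappa(s)$, and the total probability of failure is at most $\eps$ if $g_1$ is large enough.
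\end{proof}

\end{document}
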